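\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[subsubsection]{Remark}
\newtheorem{ex}[subsubsection]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mf}{\mathfrak}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Oc}{\check{\mathcal{O}}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\RR}{\mathcal{R}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Dim}{Dim}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\AV}{AV}
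\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}

\title{Harish-Chandra modules and induction from distinguished orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G_\R$ be the group of real points of a connected reductive group. We prove that every irreducible Harish-Chandra module for $G_\R$ occurs, with no loss of Gelfand--Kirillov dimension, in a module obtained by cohomological and real induction from a \emph{distinguished} module for a Levi subgroup. At integral infinitesimal character, distinguished modules are translates of quantizations of admissible vector bundles on single nilpotent orbits. We deduce that the special unipotent representations are exactly the summands of unitary representations induced from the distinguished ones, and that at integral infinitesimal character a reducible associated variety always comes from real parabolic induction. We also disprove the conjecture that unipotent representations have irreducible isotropy representations.
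\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Summary}

Let $G$ be a connected complex reductive group defined over $\R$, and let $M$ be an irreducible Harish-Chandra module for $G_\R=G(\R)$. The annihilator of $M$ determines a nilpotent orbit $\OO(M)$. Our main result (Theorem~\ref{thm-main}) produces a Levi subgroup $L_\R$ and an irreducible module $\sigma$ for it with the following properties:
\begin{itemize}
\item $M$ is a composition factor of a module obtained from $\sigma$ by cohomological induction followed by real parabolic induction.
\item $\OO(M)$ is induced from $\OO(\sigma)$ in the sense of Lusztig and Spaltenstein.
\item $\sigma$ is \emph{distinguished} (Definition~\ref{def-dist}).
\end{itemize}
Nothing is assumed about the infinitesimal character of $M$, its unitarity, or the boundary of its associated variety. The proof does not use the classification of simple groups.

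Distinguished modules are scarce. In type $A$ they are finite-dimensional, and for any semisimple group they fall into finitely many coherent families. At integral infinitesimal character they arise, by tensoring with finite-dimensional representations, from quantizations of admissible vector bundles (Proposition~\ref{prop-integral}). So the theorem is a version, for the whole admissible dual, of the prediction that representations are induced from finitely many unipotent building blocks in a way that follows the induction of orbits.

\subsection{The idea of descent}

The Langlands classification also places $M$ in an induced module. That module is usually much larger than $M$, and so it says little about $\OO(M)$. The point of Theorem~\ref{thm-main} is the second bullet above. Results of this kind were proved by Barbasch and Vogan for complex groups \cite{BV85}, and for $U(p,q)$, where every cell at the infinitesimal character of the trivial representation contains a module $A_{\mf q}(\lambda)$ \cite{BV83}.

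For a general real group, the theory of primitive ideals suggests which \emph{complex} Levi subgroup to use. It should be dual to the Bala--Carter Levi subgroup of a nilpotent orbit in the Langlands dual Lie algebra. The difficulty is to find a real form of this subgroup which accounts for the given $M$. We read it off from the wave front set of the Vogan dual $\check M$ \cite{V82}.

The mechanism is as follows. Let $e$ be a generic point of that wave front set, and let $Z$ be a semisimple element commuting with $e$. Then $Z$ is conormal to the orbit of $e$. The Fourier transform of a homogeneous distribution exchanges points and covectors, so the leading term of the character of $\check M$ is singular at $Z$ in the direction $e$. This forces $e$ to appear in the Lie algebra homology of $\check M$ along the centralizer of $Z$ (Theorem~\ref{thm-descent}). Vogan duality then turns Lie algebra homology into induction. Semisimple descent of nilpotent orbital integrals is itself a classical tool, going back to Harish-Chandra; for related computations see \cite{Ba,Ha}.

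\subsection{Applications}

Mason-Brown and Tao \cite{MBT} ask for a geometric description of the classes $[\gr M]$ attached to unipotent representations. They study how the open $K$-orbits in the associated variety are glued along orbits of codimension one. Davis and Mason-Brown \cite{DMB} describe $\gr M$ for a large class of unipotent modules having no such orbits. Yu \cite{Yu} shows that the special unipotent representations attached to a distinguished (or quasi-distinguished) dual orbit are quantizations of admissible vector bundles on single orbits.

Theorem~\ref{thm-unip} says that all special unipotent representations are direct summands of unitary representations induced from Yu's. Such a reduction was expected. Adams, Ionov, Mason-Brown and Vogan \cite{AIMV} reduce general Arthur packets to unipotent ones, and explain that their method can often reduce unipotent packets further. Yu records the suggestion of Adams that this method should reach the distinguished case, and lists that step as conjectural. For the principal orbit see \cite{MB}, and for classical groups see \cite{BMSZ}. Our argument is different and does not use Arthur parameters.

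Corollary~\ref{cor-chain} locates the source of the gluing studied in \cite{MBT}. At integral infinitesimal character, a module whose associated variety has more than one open orbit occurs, with full Gelfand--Kirillov dimension, in a module induced from a proper real parabolic subgroup. Real induction can also produce reducible isotropy representations, and Example~\ref{ex-counter} uses this to disprove \cite[Conjecture 1(1)]{MBT}.

We do not determine how the induced modules decompose. Thus the question of \cite{MBT} is reduced to that decomposition problem, and is not completely answered.

\section{Distinguished modules}

\subsection{Basic definitions}\label{ss-basic}

By a \emph{real group} we mean a linear real reductive group in the sense of \cite{V81}. This class contains the groups $G(\R)$ and is closed under passage to Levi subgroups. We write $\theta$ for a Cartan involution, $\g=\mf k\oplus\mf p$ for the complexified Cartan decomposition, and $K$ for the complexified maximal compact subgroup. An invariant form identifies $\g_\R$ with its dual. A \emph{module} is a $(\g,K)$-module of finite length. A \emph{constituent} of a virtual module is an irreducible module with nonzero coefficient in it.

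For irreducible $M$, let $\OO(M)$ be the open orbit in the associated variety of $\Ann M$. The Gelfand--Kirillov dimension of $M$ is $\Dim M=\frac12\dim\OO(M)$, and this is also the dimension of the associated variety $\AV(M)\subset\mf p$.

Let $\mf h$ be the abstract Cartan subalgebra, $\Delta$ the root system and $Q$ the root lattice. For $\lambda\in\mf h^*$, let $R(\lambda)$ be the system of integral roots and $W(\lambda)$ its Weyl group. Let $\check\g(\lambda)$ be the subalgebra of the Langlands dual $\g^\vee$ with Cartan subalgebra $\mf h^*$ and root system $R(\lambda)^\vee$. Let $\KK(\lambda)$ be the complexified Grothendieck group of modules with infinitesimal character $\lambda$.

Suppose that $\lambda$ is regular, so that it defines a positive system $R^+(\lambda)$. We use the following facts from \cite[Chapter 7]{V81}.
\begin{enumerate}[label=(C\arabic*)]
\item Each $X\in\KK(\lambda)$ is the value at $\lambda$ of a unique coherent family $\Phi_X$ on $\lambda+Q$. The group $W(\lambda)$ acts on $\KK(\lambda)$ by $wX=\Phi_X(w^{-1}\lambda)$. If $X$ is irreducible, every constituent $X'$ of $wX$ has $\OO(X')\subset\overline{\OO(X)}$.
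\item Let $\mu\in\lambda+Q$ be dominant for $R^+(\lambda)$. If $X$ is irreducible, then $\Phi_X(\mu)$ is irreducible or zero. It is zero exactly when $sX=-X$ for a simple reflection $s$ fixing $\mu$. Each irreducible module with infinitesimal character $\mu$ equals $\Phi_X(\mu)$ for a unique irreducible $X$, and has the same associated variety as $X$.
\end{enumerate}
For a Levi subgroup we use coherent families indexed by the root lattice of the ambient group. The same facts hold for them.

The Goldie rank polynomial of $\Ann M$ generates a special representation of $W(\lambda)$. Let $\F(M)$ be its family in the sense of Lusztig. It is unchanged by the translation in (C2), and
\begin{equation}\label{eq-dim}
\Dim M=|\Delta^+|-a(\F(M)),
\end{equation}
where $a$ is Lusztig's function \cite{Jo,BV82}. The Springer correspondence matches families with special nilpotent orbits; we normalize it so that the trivial representation goes to the regular orbit. If $\lambda$ is integral, then $\F(M)$ corresponds to $\OO(M)$.

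\begin{defn}\label{def-dist}
Let $M$ be irreducible with infinitesimal character $\lambda$, possibly singular. The \emph{dual orbit} $\Oc(M)$ is the special orbit in $\check\g(\lambda)$ corresponding to the family $\F(M)\otimes\sgn$. We call $M$ \emph{distinguished} if
\begin{enumerate}
\item $R(\lambda)$ has the same rank as $\Delta$, and
\item $\Oc(M)$ meets no proper Levi subalgebra of $\check\g(\lambda)$.
\end{enumerate}
\end{defn}

\begin{ex}
Finite-dimensional irreducible modules are distinguished, because their dual orbit is regular. In type $A$ there are no others. If $\g$ is semisimple, condition (1) allows only finitely many cosets $\lambda+Q$. So the distinguished modules lie in finitely many coherent families.
\end{ex}

Let $d$ be the Barbasch--Vogan duality map. For a nilpotent orbit $\Oc$ in a reductive Lie algebra, let $\beta(\Oc)$ be the dimension of the Springer fiber over a point of $d(\Oc)$. The map $d$ reverses the closure order and is injective on special orbits. It corresponds to tensoring families with $\sgn$, and it takes saturation from a Levi subalgebra to induction \cite[Section 3 and Appendix]{BV85}. Therefore:
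\begin{enumerate}[label=(D\arabic*)]
\item If $\Oc$ corresponds to the family $\F\otimes\sgn$, then $\beta(\Oc)=a(\F)$.
\item The function $\beta$ is strictly increasing on special orbits, for the closure order.
\item An orbit in a Levi subalgebra and its saturation have the same value of $\beta$.
\end{enumerate}
Distinguished orbits are even, and hence special.

\subsection{Families and coherent continuation}

For an irreducible representation $\tau$ of a Weyl group, let $\epsilon_\tau$ be its central idempotent. For a family $\F$, put $\epsilon_\F=\sum_{\tau\in\F}\epsilon_\tau$.

The next lemma is discussed in \cite{McG,BMSZ}. The second of these papers establishes it only under a hypothesis excluding the types $E$ and $F$, so we give a proof.

\begin{lem}\label{lem-cell}
Let $X$ be irreducible with regular infinitesimal character $\lambda$. Then every constituent of $X-\epsilon_{\F(X)}X$ has smaller Gelfand--Kirillov dimension than $X$.
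\end{lem}

\begin{proof}
Put $U=U(\g)$ and $A=U/\Ann X$. Let $\mathcal H$ be the category of finitely generated $(U,A)$-bimodules which have generalized infinitesimal character $\lambda$ on the left, and on which $\ad\g$ integrates to the adjoint group. Its objects have finite length. Call a bimodule \emph{small} if its Gelfand--Kirillov dimension is less than that of $A$. Call a module \emph{small} if its Gelfand--Kirillov dimension is less than that of $X$.

Modulo small objects, the Grothendieck group of $\mathcal H$ is the left cell representation attached to $\Ann X$. All of its irreducible summands lie in $\F(X)$ \cite[Section 3]{BV85}. So $[A]-\epsilon_{\F(X)}[A]$ is a combination of small bimodules.

Consider the right exact functor $B\mapsto B\otimes_AX$. It takes $A$ to $X$ and small bimodules to small modules. It commutes with projective functors, through which $W(\lambda)$ acts on both Grothendieck groups \cite{BG}. It therefore suffices to show that it is exact modulo small modules. We show that $\Tor_1^A(B,X)$ is killed by an ideal $\mf j\subset U$ with $U/\mf j$ small.

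We may assume that $B$ is simple. If $B$ is small, take $\mf j$ to be its left annihilator. Otherwise $B$ is a faithful right $A$-module. Its torsion submodule is a sub-bimodule. This cannot be all of $B$: since $B$ is finitely generated on the left, one regular element of $A$ would then kill $B$. Thus $B$ is torsion-free over the prime Noetherian ring $A$, so it embeds in a free right $A$-module.

Let $E=\End_A(B)$, and let $E_0\subset E$ be the ideal of maps which factor through a free module of finite rank. Given nonzero $f,g\in E$, choose $b,b'\in B$ and $\varphi,\psi\in\Hom_A(B,A)$ with $\psi(fb)\ne0$ and $\varphi(gb')\ne0$. Then choose $c\in A$ with $\psi(fb)\,c\,\varphi(gb')\neq0$. The map $k\colon x\mapsto bc\,\varphi(x)$ lies in $E_0$, and $fkg\ne0$. Hence $E$ is prime and $E_0\ne0$.

Since $B$ is a quotient of $F\otimes A$ for some finite-dimensional $F$, the bimodule $E$ embeds in $B\otimes F^*$. So $E$ is finitely generated over $U$ on each side, and its Gelfand--Kirillov dimension is at most that of $A$. A nonzero ideal in a prime Noetherian ring contains a regular element, so $E/E_0$ is small. Take $\mf j=\ker(U\to E/E_0)$. Its elements act on $B$ by maps which factor through free modules, and so they kill $\Tor_1^A(B,X)$.
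\end{proof}

\begin{cor}\label{cor-cell}
Let $\lambda$ be regular and $Y\in\KK(\lambda)$. Let $X$ be a constituent of $Y$ such that $\OO(X)$ is maximal among the orbits of the constituents of $Y$. Then $\epsilon_\tau Y\neq0$ for some $\tau\in\F(X)$.
\end{cor}

\begin{proof}
By (C1), only constituents $X'$ with $\OO(X')=\OO(X)$ contribute to the coefficient of $X$ in $\epsilon_{\F(X)}Y$. By Lemma~\ref{lem-cell}, modulo smaller modules, $\epsilon_{\F(X)}X'$ equals $X'$ if $\F(X')=\F(X)$ and is zero otherwise. So $X$ has the same coefficient in $\epsilon_{\F(X)}Y$ as in $Y$.
\end{proof}

\subsection{Vogan duality}

Let $\lambda$ be regular. The space $\KK(\lambda)$ has a basis of standard modules $I(\gamma)$ and a basis of irreducible modules $\overline I(\gamma)$. Both are indexed by conjugacy classes of regular characters $\gamma$ of $\theta$-stable Cartan subgroups, which we call \emph{parameters}. A parameter identifies its Cartan subalgebra with $\mf h$, by matching its weight with $\lambda$. In this way $\theta$ induces an involution $\theta_\gamma$ of $R(\lambda)$.

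\begin{theorem}[{\cite[Theorem 1.15 and Sections 11--14]{V82}; see also \cite{ABV}}]\label{thm-duality}
Let $\mathcal B$ be a block of parameters with regular infinitesimal character $\lambda$. There is a real group $\check G_\R$ with root system $R(\lambda)^\vee$, a block $\check{\mathcal B}$ for it with regular integral infinitesimal character, and a bijection $\gamma\mapsto\check\gamma$ from $\mathcal B$ to $\check{\mathcal B}$, with the following properties:
\begin{enumerate}[label=(\roman*)]
\item $\theta_{\check\gamma}(\alpha^\vee)=-(\theta_\gamma\alpha)^\vee$ for $\alpha\in R(\lambda)$.
\item There is a perfect pairing between the spans of the two blocks for which, up to signs, the bases $I(\gamma)$ and $I(\check\gamma)$ are dual, and so are the bases $\overline I(\gamma)$ and $\overline I(\check\gamma)$.
\item $\langle wX,wY\rangle=\sgn(w)\langle X,Y\rangle$ for $w\in W(\lambda)$.
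\end{enumerate}
\end{theorem}

If $M=\overline I(\gamma)$, we write $\check M=\overline I(\check\gamma)$.

\begin{cor}\label{cor-dual}
We have $\OO(\check M)=\Oc(M)$.
\end{cor}

\begin{proof}
Let $f(w)$ be the coefficient of $M$ in $wM$. By Lemma~\ref{lem-cell}, $f$ is a sum of matrix coefficients of members of $\F(M)$. By (ii) and (iii), $\sgn(w)f(w)$ is the coefficient of $\check M$ in $w^{-1}\check M$. So $f$ is also a sum of matrix coefficients of members of $\F(\check M)\otimes\sgn$. Since $f(1)=1$, the two families coincide.
\end{proof}

\section{Descent of wave front sets}\label{sec-descent}

\subsection{Overview}

In this section $G_\R$ is any real group and $N$ is an irreducible module. We show that the Lie algebra homology of $N$ along a suitable real form of the Bala--Carter Levi subalgebra of $\OO(N)$ is as large as one could expect (Theorem~\ref{thm-descent}). In~\ref{ss-standard} we restate this in terms of standard modules. In Section~\ref{sec-induction} the result will be applied to $N=\check M$.

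\subsection{The Levi subalgebra attached to a leading nilpotent}

Write $\Theta_Y$ for the character of a virtual module $Y$.

\begin{theorem}[\cite{BV80,SV}]\label{thm-BV}
As $t\to0^+$ there is an asymptotic expansion of distributions on $\g_\R$,
\[
\Theta_Y(\exp tX)\sim\sum_{i\ge i_0}t^iE_i(X).
\]
Each $E_i$ is tempered, invariant and homogeneous of degree $i$. Its Fourier transform is supported in the union of the sets $\overline{\OO(\sigma)}$, where $\sigma$ runs over the constituents of $Y$.

If $Y=N$ is irreducible, the expansion begins with a term $t^{-\Dim N}D$, where $\widehat D$ is a nonzero linear combination of the invariant measures on the $G_\R$-orbits in $\OO(N)\cap\g_\R$.
\end{theorem}

Fix a point $e$ on an orbit which has nonzero coefficient in $\widehat D$. After conjugation, $e$ belongs to a real $\mf{sl}_2$-triple whose span is $\theta$-stable. Choose a $\theta$-stable Cartan subalgebra
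\[
\mf s_\R=\mf s_a\oplus\mf s_c
\]
of the centralizer of the triple in $\g_\R$, with split part $\mf s_a$ and compact part $\mf s_c$. Let $\mf l\subset\mf l_1$ be the centralizers in $\g$ of $\mf s_\R$ and of $\mf s_a$. Then $e$ is a distinguished nilpotent element of $\mf l$.

Choose generic elements $Z_a\in\mf s_a$ and $Z_c\in\mf s_c$, and define:
\begin{itemize}
\item $\mf u_1\subset\g$, the sum of the negative eigenspaces of $\ad Z_a$.
\item $\mf u_2\subset\mf l_1$, the sum of the negative eigenspaces of $\ad(iZ_c)$.
\item $\Omega$, the set of $X\in\mf l_\R$ such that $\ad X$ is invertible on $\g/\mf l$ and its eigenvalues on $\mf u_1$ have negative real part.
\end{itemize}
Thus $\mf l_1+\mf u_1$ is a real parabolic subalgebra of $\g$, and $\mf l+\mf u_2$ is a $\theta$-stable parabolic subalgebra of $\mf l_1$. The set $\Omega$ is an open cone containing $Z=Z_a+Z_c$. Put $\mf u=\mf u_1+\mf u_2$, and define a virtual module for $L_\R$ by
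\[
r(N)=\sum_{i,j}(-1)^{i+j}H_j(\mf u_2,H_i(\mf u_1,N)).
\]

\begin{lem}\label{lem-osborne}
For small $X\in\Omega$ which are regular semisimple in $\g$,
\[
\det\bigl(1-e^{\ad X}\mid\mf u\bigr)\,\Theta_N(\exp X)=\Theta_{r(N)}(\exp X).
\]
\end{lem}

\begin{proof}
The corresponding identity for a real parabolic subalgebra holds at regular elements of the Levi subgroup whose eigenvalues on the nilradical have modulus less than one \cite[Theorem 3.6]{HS}. For a $\theta$-stable parabolic subalgebra it holds at all regular elements of the Levi subgroup \cite[Section 8]{V79}. Apply the first to $\mf u_1$ and the second to $\mf u_2$.
\end{proof}

\subsection{The descent theorem}

\begin{theorem}\label{thm-descent}
Some constituent $\sigma$ of $r(N)$ satisfies $e\in\overline{\OO(\sigma)}$.
\end{theorem}

\begin{proof}
If $\mf l=\g$ there is nothing to prove. If $e=0$, we need only know that $r(N)\ne0$; this follows from Lemma~\ref{lem-osborne}, since $N$ is then finite-dimensional. So we may assume that $e$ and $Z$ are nonzero.

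We use the following theorem twice \cite[Theorem 8.1.8]{Ho}. If $u$ is a homogeneous distribution on a real vector space, and $x$ and $\xi$ are nonzero, then
\begin{equation}\label{eq-hormander}
(x,\xi)\in\WF(u)\iff(\xi,-x)\in\WF(\widehat u).
\end{equation}

Near $e$, the distribution $\widehat D$ is a nowhere vanishing smooth density on the submanifold $G_\R\cdot e$. So its wave front set at $e$ consists of all nonzero conormal vectors. The element $Z$ commutes with $e$, and hence is orthogonal to $[\g_\R,e]$. By \eqref{eq-hormander}, we get $(Z,e)\in\WF(D)$.

The action map $G_\R\times\Omega\to\g_\R$ is a submersion. Hence invariant distributions can be restricted to $\Omega$. This restriction is continuous, and it is the usual one on locally integrable functions. Near $(0,Z)$, the map
\[
\mf l_\R^\perp\times\Omega\to\g_\R,\qquad (V,X)\mapsto\Ad(\exp V)X
\]
is a diffeomorphism. It pulls $D$ back to $1\otimes D|_\Omega$, and the covector $e$ back to $(0,e)$. Therefore
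\begin{equation}\label{eq-wf}
(Z,e)\in\WF(D|_\Omega).
\end{equation}

Put $m=\dim\mf u$ and $p(X)=\det(-\ad X\mid\mf u)$. The polynomial $p$ has no zeros on $\Omega$. By Lemma~\ref{lem-osborne},
\[
\lim_{t\to0^+}t^{\Dim N-m}\,\Theta_{r(N)}(\exp tX)=p(X)\,D|_\Omega(X)
\]
as distributions on $\Omega$. Now apply Theorem~\ref{thm-BV} to $r(N)$, and let $E$ be the term of degree $m-\Dim N$. By uniqueness of asymptotic expansions, $E|_\Omega=p\,D|_\Omega$. So $(Z,e)\in\WF(E)$ by \eqref{eq-wf}.

The distribution $E$ is homogeneous on all of $\mf l_\R$. A second application of \eqref{eq-hormander} shows that $e$ lies in the support of $\widehat E$. The claim now follows from the support statement in Theorem~\ref{thm-BV}.
\end{proof}

\subsection{Reformulation in terms of standard modules}\label{ss-standard}

Assume now that $N$ has regular, integral and dominant infinitesimal character $\lambda$. Let $W$ be the Weyl group. For a set $J$ of simple roots, write $R_J$, $W_J$ and $\mf l_J$ for the corresponding root system, Weyl group and standard Levi subalgebra.

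Let $H$ be a $\theta$-stable Cartan subgroup, and let $\mf b$ be a Borel subalgebra containing its Lie algebra, with nilradical $\mf n$. Identify this Cartan subalgebra with $\mf h$ so that the roots of $\mf n$ are negative. We write $\rho(\mf n)$ for half the sum of the roots of $\mf n$, and similarly for other nilradicals. For a character $\Lambda$ of $H$, put
\[
c_{\mf b,\Lambda}(X)=\sum_i(-1)^i[H_i(\mf n,X):\Lambda].
\]
We need two standard properties of these functionals. In both, $d\Lambda=\lambda+\rho(\mf n)$.
\begin{enumerate}[label=(H\arabic*)]
\item Up to signs, the $c_{\mf b,\Lambda}$ are the coordinate functions on $\KK(\lambda)$ for the basis of standard modules. If $(\mf b,\Lambda)$ corresponds to the parameter $\delta$, then $\theta_\delta$ is the action of $\theta$ on the roots of $H$. Indeed, $c_{\mf b,\Lambda}$ computes the Euler characteristic of the fiber at $\mf b$ of the Beilinson--Bernstein localization \cite{V83,HMSW}.
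\item $c_{\mf b,\Lambda}(yX)=c_{\mf b,\Lambda\otimes e^{y\lambda-\lambda}}(X)$ for $y\in W$. This is the usual formula for the coherent continuation of characters. It holds because the Euler characteristic of $\mf n$-homology commutes with tensoring by finite-dimensional modules \cite[Chapter 7]{V81}.
\end{enumerate}

\begin{prop}\label{prop-coeff}
There exist
\begin{itemize}
\item a set $J$ of simple roots, and a distinguished orbit $\OO_J\subset\mf l_J$ with saturation $\OO(N)$,
\item an irreducible representation $\tau$ of $W_J$, whose family corresponds to a special orbit $\OO'$ with $\OO_J\subset\overline{\OO'}$,
\item an element $w\in W$ such that $w^{-1}J$ consists of positive roots, and
\item a parameter $\delta$ with $\theta_\delta R_J=R_J$,
\end{itemize}
such that $I(\delta)$ has nonzero coefficient when $\epsilon_\tau wN$ is expanded in standard modules.
\end{prop}

\begin{proof}
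Let $J$ be the type of the parabolic subalgebra $\mf l+\mf u$, and let $\OO_J$ be the orbit of $e$ in $\mf l$. Take $\sigma$ as in Theorem~\ref{thm-descent}, with $\OO'=\OO(\sigma)$ maximal. By the Casselman--Osborne theorem, $\sigma$ has infinitesimal character $w\lambda+\rho(\mf u)$ for some $w\in W$. We may choose $w$ so that $w\lambda$ is dominant for $J$.

Let $Y$ be the component of $r(N)$ with this infinitesimal character. By Corollary~\ref{cor-cell}, $\epsilon_\tau Y\ne0$ for some $\tau\in\F(\sigma)$. Apply (H1) to $L_\R$. We obtain a Cartan subgroup $H\subset L_\R$, a Borel subalgebra $\mf b\subset\mf l+\mf u$, and a character $\Lambda$ with $d\Lambda=w\lambda+\rho(\mf n)$, such that
\[
c_{\mf b\cap\mf l,\Lambda}(\epsilon_\tau Y)\ne0.
\]

Put $\Lambda_0=\Lambda\otimes e^{\lambda-w\lambda}$. For $y\in W_J$ we have
\[
c_{\mf b\cap\mf l,\Lambda}(yY)
=c_{\mf b\cap\mf l,\,\Lambda\otimes e^{yw\lambda-w\lambda}}(Y)
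=c_{\mf b,\,\Lambda_0\otimes e^{yw\lambda-\lambda}}(N)
=c_{\mf b,\Lambda_0}(ywN).
\]
The outer equalities are (H2) for $L_\R$ and for $G_\R$. The middle one comes from the Hochschild--Serre spectral sequence. Hence $c_{\mf b,\Lambda_0}(\epsilon_\tau wN)\ne0$.

Let $\delta$ correspond to $(\mf b,\Lambda_0)$ under (H1). Since $\mf l$ is $\theta$-stable, $\theta_\delta$ preserves $R_J$.
\end{proof}

\section{Induced modules}\label{sec-induction}

From now on, $G_\R$ is the group of real points of a connected reductive group.

\subsection{Induction data}

\begin{defn}
An \emph{induction datum} is a triple $(L_\R,\mf q,P)$ given as follows:
\begin{itemize}
\item $P\subset G_\R$ is a real parabolic subgroup, with $\theta$-stable Levi factor $G_{1,\R}$.
\item $\mf q=\mf l+\mf u$ is a $\theta$-stable parabolic subalgebra of $\g_1$, with Levi subgroup $L_\R\subset G_{1,\R}$.
\end{itemize}
We allow $P=G_\R$ and $\mf q=\g_1$.
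\end{defn}

Let $\RR^i_{\mf q}$ be the cohomological induction functors of \cite{KV}, which add $\rho(\mf u)$ to the infinitesimal character. Let $\Ind_P$ be normalized parabolic induction. Put $S=\dim(\mf u\cap\mf k)$ and
\[
\I(\sigma)=\sum_i(-1)^{S-i}\,\Ind_P\RR^i_{\mf q}(\sigma).
\]
This operation has the following standard properties \cite{V81,KV}.
\begin{enumerate}[label=(I\arabic*)]
\item $\I$ takes coherent families to coherent families. In particular, it commutes with the action of the integral Weyl group of $L_\R$.
\item If $\sigma$ is irreducible and $X$ is a composition factor of $\Ind_P\RR^i_{\mf q}(\sigma)$, then $\OO(X)$ lies in the closure of the induced orbit $\Ind_{\mf l}^{\g}\OO(\sigma)$. By \eqref{eq-dim}, it follows that $a(\F(X))\ge a(\F(\sigma))$, with equality exactly when $\OO(X)$ is the induced orbit.
\item Let $\gamma$ be a parameter for $G_\R$ whose Cartan subgroup lies in $L_\R$, and whose weight is positive on the integral roots of $\mf u$. Then $I(\gamma)=\I(I_L)$ for a standard module $I_L$ of $L_\R$.
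\end{enumerate}
In the good range, (I3) is induction in stages. The general case follows from (I1), because adding a positive multiple of $2\rho(\mf u)$ to the weight crosses no integral wall of $\g_1$.

\subsection{The induction datum attached to a parameter}

\begin{lem}\label{lem-datum}
Let $\gamma$ be a parameter with regular infinitesimal character $\lambda$. Let $J$ be a set of simple roots of $R^+(\lambda)$ with $\theta_\gamma R_J=R_J$. Then there is an induction datum to which (I3) applies, such that $R_J$ is the system of integral roots of $\mf l$ and has the same rank as $[\mf l,\mf l]$.
\end{lem}

\begin{proof}
Identify $\mf h$ with the Cartan subalgebra of $\gamma$. Let $\mf z\subset\mf h$ be the common kernel of the roots in $J$. It is $\theta$-stable and defined over $\R$. Write $\mf z=\mf z^+\oplus\mf z^-$ for the eigenspaces of $\theta$.

Let $\mf l$ and $\g_1$ be the centralizers of $\mf z$ and $\mf z^-$. The roots of $\mf l$ are the roots in the span of $J$, which gives the assertions about $R_J$. The subalgebra $\g_1$ belongs to the Levi factor of a real parabolic subgroup $P$.

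Let $\Sigma$ be the set of roots of $\g_1$ which lie in $R^+(\lambda)\smallsetminus R_J$. If $\alpha\in\Sigma$, then $\theta\alpha-\alpha$ vanishes on $\mf z$, so it lies in the span of $J$. Since $J$ consists of simple roots, $\theta\alpha\in\Sigma$. The group $W_J$ also preserves $\Sigma$. Hence $\xi_0=\sum_{\alpha\in\Sigma}\alpha^\vee$ lies in $\mf z^+$. It is positive on $\Sigma$, because $\Sigma$ is the set of roots of a nilradical in the integral root system of $\g_1$.

Choose a generic $\xi\in\mf z^+$ close to $\xi_0$ on which all roots are real. It defines a $\theta$-stable parabolic subalgebra $\mf q=\mf l+\mf u$ of $\g_1$, and the integral roots of $\mf u$ are exactly those in $\Sigma$.
\end{proof}

\subsection{The main result}

\begin{theorem}\label{thm-main}
Let $M$ be any irreducible Harish-Chandra module for $G_\R$. There is an induction datum $(L_\R,\mf q,P)$ and a distinguished irreducible module $\sigma$ for $L_\R$ such that:
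\begin{enumerate}[label=(\roman*)]
\item $M$ is a constituent of $\I(\sigma)$. In particular, $M$ is a composition factor of $\Ind_P\RR^i_{\mf q}(\sigma)$ for some $i$.
\item $\OO(M)=\Ind_{\mf l}^{\g}\OO(\sigma)$.
\item $\Oc(M)$ is the saturation of $\Oc(\sigma)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\mu$ be the infinitesimal character of $M$. Choose a regular $\lambda\in\mu+Q$ such that $\mu$ is dominant for $R^+(\lambda)$. By (C2), $M=\Phi_{M_0}(\mu)$ for an irreducible $M_0\in\KK(\lambda)$.

\emph{Step 1: transposing the descent.} Apply Proposition~\ref{prop-coeff} to the group $\check G_\R$ and the module $\check M_0$. We obtain $J$, $\OO_J$, $\OO'$, $\tau$, $w$ and $\delta$. We also regard $J$ as a set of simple roots of $R^+(\lambda)$. By Corollary~\ref{cor-dual}, the saturation of $\OO_J$ is $\Oc(M)$.

The parameter $\delta$ lies in the block of $\check M_0$, so $\delta=\check\gamma$ for some $\gamma$. Put $\tau'=\tau\otimes\sgn$. Theorem~\ref{thm-duality} gives $\theta_\gamma R_J=R_J$ and
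\[
0\ne\langle I(\gamma),\epsilon_\tau w\check M_0\rangle
=\pm\langle w^{-1}\epsilon_{\tau'}I(\gamma),\check M_0\rangle.
\]
So $M_0$ is a constituent of $w^{-1}\epsilon_{\tau'}I(\gamma)$.

Take the induction datum of Lemma~\ref{lem-datum}. By (I1) and (I3), we have $\epsilon_{\tau'}I(\gamma)=\I(\epsilon_{\tau'}I_L)$. Hence $\epsilon_{\tau'}I_L$ has a constituent $\sigma_0$ such that
\begin{equation}\label{eq-occurs}
M_0\text{ is a constituent of }w^{-1}\I(\sigma_0).
\end{equation}

\emph{Step 2: identifying the orbits.} Among the constituents of $\epsilon_{\tau'}I_L$, choose $\sigma_1$ with maximal orbit subject to $\OO(\sigma_0)\subset\overline{\OO(\sigma_1)}$. Take $\sigma_1=\sigma_0$ if possible. By Corollary~\ref{cor-cell}, $\tau'\in\F(\sigma_1)$, so $\Oc(\sigma_1)=\OO'$. Now
\[
a(\F(M))\ \ge\ a(\F(\sigma_0))\ \ge\ a(\F(\sigma_1))\ =\ \beta(\OO')\ \ge\ \beta(\OO_J)\ =\ \beta(\Oc(M))\ =\ a(\F(M)).
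\]
The first inequality follows from \eqref{eq-occurs}, (C1) and (I2). The second follows from \eqref{eq-dim}, and the remaining steps from (D1)--(D3).

Thus all three inequalities are equalities. The first gives $\OO(M)=\Ind_{\mf l}^{\g}\OO(\sigma_0)$, the second gives $\sigma_1=\sigma_0$, and the third gives $\OO'=\OO_J$. So $\Oc(\sigma_0)=\OO_J$. Together with the rank statement in Lemma~\ref{lem-datum}, this shows that $\sigma_0$ is distinguished.

\emph{Step 3: returning to $\mu$.} For $\nu\in\lambda+Q$, put $\Psi(\nu)=\Phi_{\sigma_0}(\nu-\rho(\mf u))$. The coherent family through $w^{-1}\I(\sigma_0)$ is $\nu\mapsto\I(\Psi(w\nu))$. Expand it in the families $\Phi_X$ with $X$ irreducible, and evaluate at $\mu$. By \eqref{eq-occurs} and (C2), $M$ is a constituent of $\I(\sigma)$, where $\sigma=\Psi(w\mu)$.

In particular, $\sigma\ne0$. Since $w^{-1}J$ consists of positive roots, $w\mu$ is dominant for $J$. So $\sigma$ is irreducible by (C2), with the same orbit and the same family as $\sigma_0$.
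\end{proof}

\begin{rmk}
The proof works for every choice of $e$ and $\mf s_\R$ in Section~\ref{sec-descent}. By Theorem~\ref{thm-duality}(i), the split part of $\mf s_\R$ produces cohomological induction and the compact part produces real induction. In particular, if $\lambda$ is integral and the reductive centralizer of $e$ in $\check G_\R$ is split, we may take $P=G_\R$. For the block of the trivial representation of $U(p,q)$, the dual group is $GL(p+q,\R)$ and this is always the case. This accounts for the result of \cite{BV83} mentioned in the introduction.
\end{rmk}

\begin{rmk}
The theorem fails for nonlinear groups. Torasso's genuine representation of the double cover of $SL(3,\R)$ is attached to the minimal orbit \cite{To}. Its infinitesimal character is $\rho/2$, so it is not distinguished. The minimal orbit is induced only from the zero orbit of $\mf{gl}_2$, and the preimage of $GL(2,\R)$ has no genuine finite-dimensional representation.
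\end{rmk}

\section{An application to unipotent representations}

Let $\OO^\vee\subset\g^\vee$ be a nilpotent orbit, and let $(e^\vee,h^\vee,f^\vee)$ be an $\mf{sl}_2$-triple for it with $h^\vee\in\mf h^*$. An irreducible module is \emph{special unipotent} for $\OO^\vee$ if its annihilator is the maximal ideal with infinitesimal character $h^\vee/2$. Equivalently, it has this infinitesimal character and its orbit lies in $\overline{d(\OO^\vee)}$.

We recall two facts from \cite[Section 5]{BV85}. Let $X$ be irreducible with real infinitesimal character $\mu$.
\begin{enumerate}[label=(U\arabic*)]
\item $\Oc(X)$ lies in the closure of the Richardson orbit of $\check\g(\mu)$ induced from the centralizer of $\mu$. The two orbits are equal if and only if $\Ann X$ is maximal.
\item If $h$ is the neutral element of a triple for $\Oc(X)$, then $|\mu|\ge|h/2|$. Equality holds only if $\mu$ is conjugate to $h/2$ in $\check\g(\mu)$.
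\end{enumerate}
The second fact follows from the first. By (U1), $\Oc(X)$ meets the sum of the eigenspaces of $\ad\mu$ with eigenvalue at least $1$, and $h/2$ is, up to conjugacy, the unique shortest real semisimple element with this property.

\subsection{The distinguished case}

\begin{theorem}[Yu \cite{Yu}]\label{thm-yu}
Let $G$ be simple and simply connected, and let $\OO^\vee$ be distinguished. Taking associated cycles is a bijection from the special unipotent modules for $\OO^\vee$ to the irreducible admissible vector bundles on the $K$-orbits in $d(\OO^\vee)\cap\mf p$. All of these modules are unitary.
\end{theorem}

For a complex group viewed as a real group, the associated variety of an irreducible module always has a single open orbit, and special unipotent modules are unitary by \cite{DMB}. So for every simply connected semisimple $G$, the special unipotent modules for a distinguished $\OO^\vee$ are unitary and have a single open orbit in their associated variety.

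\begin{prop}\label{prop-integral}
Let $\sigma$ be distinguished, with integral infinitesimal character.
\begin{enumerate}[label=(\roman*)]
\item If $G$ is semisimple and simply connected, then $\sigma$ is a composition factor of $F\otimes\sigma'$, where $F$ is finite-dimensional and $\sigma'$ is special unipotent for $\Oc(\sigma)$. Moreover, $\AV(\sigma)=\AV(\sigma')$.
\item For any $G$, the variety $\AV(\sigma)$ is the closure of one $K$-orbit.
\end{enumerate}
\end{prop}

\begin{proof}
(i). Let $h^\vee$ be the dominant neutral element for $\Oc(\sigma)$. The weight $h^\vee/2$ is integral, because a distinguished orbit is even. After translating by a weight, we may assume that the infinitesimal character of $\sigma$ is regular, dominant, and lies in $h^\vee/2+Q$.

Consider the Harish-Chandra cell of $\sigma$. Each member is a composition factor of the tensor product of any other member with a finite-dimensional module, so all members have the same associated variety. The cell representation contains the special representation in $\F(\sigma)$ \cite{BV83,McG}.

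By (U1), this special representation is generated by the Goldie rank polynomial of the maximal ideal at $h^\vee/2$. That polynomial does not vanish at $h^\vee/2$. So the cell representation has a nonzero vector fixed by the stabilizer $W_0$ of $h^\vee/2$.

If $\Phi_X(h^\vee/2)$ vanished for every $X$ in the cell, then by (C2) averaging over $W_0$ would kill the cell representation. So $\sigma'=\Phi_X(h^\vee/2)$ is nonzero for some $X$. It is special unipotent by (U1).

(ii). Pull $\sigma$ back to the real points of the simply connected cover of $[G,G]$. It becomes a finite sum of distinguished modules which are conjugate under $K$. Now apply (i) and Theorem~\ref{thm-yu}.
\end{proof}

\subsection{Special unipotent representations}

\begin{defn}
A \emph{unipotent datum} for $\OO^\vee$ is an induction datum $(L_\R,\mf q,P)$ together with an irreducible module $\sigma$ for $L_\R$, such that:
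\begin{itemize}
\item $\OO^\vee$ is the saturation of a distinguished orbit $\OO_L^\vee$ in the Levi subalgebra $\mf l^\vee\subset\g^\vee$.
\item The annihilator of $\sigma$ in $U([\mf l,\mf l])$ is the special unipotent ideal for $\OO^\vee_L$.
\item The center of $\mf l$ acts on $\sigma$ by $-\rho(\mf u)$.
\end{itemize}
\end{defn}

\begin{theorem}\label{thm-unip}
For every unipotent datum, the module $\Ind_P\RR^S_{\mf q}(\sigma)$ is unitary (possibly zero). The special unipotent modules for $\OO^\vee$ are exactly the irreducible direct summands of these modules.
\end{theorem}

\begin{proof}
Take a unipotent datum. The weight $\rho(\mf u)$ vanishes on the split part of the center of $\mf l$. So Theorem~\ref{thm-yu} and the paragraph after it show that $\sigma$ is unitary for a subgroup of finite index in $L_\R$, and hence for $L_\R$. The module $\sigma$ is weakly unipotent by \cite[Proposition 5.10]{BV85}, and the third bullet places it in the weakly fair range.

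In this situation Vogan's theorem says that $\RR^i_{\mf q}(\sigma)=0$ for $i\ne S$, and that $\RR^S_{\mf q}(\sigma)$ is unitary (\cite{V84}, \cite[Chapter XII]{KV}). So $\I(\sigma)$ is the class of the unitary module $\Ind_P\RR^S_{\mf q}(\sigma)$, and its constituents are direct summands. They have infinitesimal character $h^\vee/2$. By (I2), their orbits lie in the closure of $\Ind_{\mf l}^{\g}d(\OO_L^\vee)=d(\OO^\vee)$. Hence they are special unipotent.

Conversely, let $M$ be special unipotent for $\OO^\vee$, and take $(L_\R,\mf q,P)$ and $\sigma$ from Theorem~\ref{thm-main}. It suffices to show that they form a unipotent datum.

Write the infinitesimal character of $\sigma$ as $\mu-\rho(\mf u)$. Then $\mu$ represents the infinitesimal character of $M$, so we may choose the triple with $h^\vee=2\mu$. The element $e^\vee$ lies in $\check\g(\mu)$ and is even there. Its orbit is therefore the Richardson orbit in (U1), and so it equals $\Oc(M)$.

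Let $h_L$ be a neutral element for $\Oc(\sigma)\subset\check{\mf l}(\mu)$. By Theorem~\ref{thm-main}(iii), $h_L$ is conjugate to $h^\vee$ in $\check\g(\mu)$. Hence $|\mu|=|h_L/2|$. Now apply (U2) to the $\mf l$-module $\sigma\otimes\C_{\rho(\mf u)}$; this is legitimate because (U1) and (U2) depend only on the annihilator. We conclude that $h_L$ may be taken to be $2\mu$. In particular, $\mu$ vanishes on the center of $\mf l$, which is the third bullet.

The centralizer in $\mf l^\vee$ of a triple with neutral element $2\mu$ lies in $\check{\mf l}(\mu)$. Since $\sigma$ is distinguished, this centralizer is the center of $\check{\mf l}(\mu)$, which equals the center of $\mf l^\vee$. So the triple is distinguished in $\mf l^\vee$. It is then even, so $\check{\mf l}(\mu)=\mf l^\vee$. This gives the first bullet, with $\OO_L^\vee=\Oc(\sigma)$. Finally, $\Oc(\sigma)$ is the Richardson orbit for the centralizer of $\mu$ in $\mf l^\vee$, so (U1) gives the second bullet.
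\end{proof}

\begin{rmk}
By \cite{AIMV}, every member of an Arthur packet is obtained from a unipotent packet by inductions which preserve unitarity. Together with Theorem~\ref{thm-unip}, this builds all Arthur packets of real groups from the distinguished case. In particular, their unitarity, which is already known, depends only on that case.
\end{rmk}

\subsection{Reducible associated varieties}

In the language of \cite{MBT}, the next result says when the chain attached to $M$ can have more than one irreducible component.

\begin{cor}\label{cor-chain}
Let $M$ be irreducible, with integral infinitesimal character. Suppose that $\AV(M)$ has more than one open $K$-orbit. Then there is a proper real parabolic subgroup $P$, and an irreducible module $Y$ for its Levi factor, such that $M$ is a composition factor of $\Ind_PY$ and $\OO(M)$ is induced from $\OO(Y)$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm-main}, and suppose that $P=G_\R$. The associated variety of a module cohomologically induced from $\sigma$ is contained in
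\[
V=K\cdot\bigl(\AV(\sigma)+\mf u\cap\mf p\bigr).
\]
By Proposition~\ref{prop-integral}(ii), $K$ permutes the irreducible components of $V$ transitively. So $V$ is the closure of one $K$-orbit. By Theorem~\ref{thm-main}(ii), $V\subset\overline{\OO(M)}\cap\mf p$, and hence $\dim V\le\Dim M$. Therefore $\AV(M)=V$, contrary to the hypothesis.

So $P$ is proper. Choose a composition factor $Y$ of $\RR^i_{\mf q}(\sigma)$ such that $M$ occurs in $\Ind_PY$. By (I2), the orbit induced from $\OO(Y)$ lies between $\OO(M)$ and $\Ind_{\mf l}^{\g}\OO(\sigma)$ in the closure order. These two orbits are equal.
\end{proof}

\subsection{Isotropy representations}

Conjecture 1(1) of \cite{MBT}, attributed there to \cite{V91}, predicts that for a unipotent module $M$ the class $[\gr M]$ is irreducible on each open $K$-orbit of $\AV(M)$. Theorem~\ref{thm-yu} confirms this for distinguished orbits of simply connected simple groups. The property does not survive real induction.

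\begin{ex}\label{ex-counter}
Let $G_\R=PGSp(6,\R)$, the real points of the split adjoint group of type $C_3$. We write its representations as representations of $GSp(6,\R)$ with trivial central character. Let
\[
M=\sgn\times\sgn\rtimes\,\mathbf 1
\]
be unitarily induced from the parabolic subgroup $P$ with Levi factor $GL(1,\R)^2\times GSp(2,\R)$. Its infinitesimal character is $(1,0,0)$, which is $h^\vee/2$ for the orbit $\OO^\vee=(3,1^4)$ in $\mf{so}_7$. The Richardson orbit of $P$ is $(4,2)=d(\OO^\vee)$. So every composition factor of $M$ is special unipotent.

\emph{The module $M$ is irreducible.} The trivial representation of $GSp(2,\R)$ is a quotient of $|\cdot|\rtimes|\cdot|^{-1/2}$. The principal series $\sgn\times|\cdot|$ of $GL(2,\R)$ is irreducible, and hence isomorphic to $|\cdot|\times\sgn$. Using this twice, we see that $M$ is a quotient of
\begin{equation}\label{eq-std}
|\cdot|\times\sgn\times\sgn\rtimes\,|\cdot|^{-1/2}.
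\end{equation}
Consider the tempered principal series $\sgn\times\sgn\rtimes\,1$ of $GSp(4,\R)$. The image of its Langlands parameter is generated by one semisimple element of $GSp(4,\C)$. This group has simply connected derived group, so the centralizer of that element is connected. The $R$-group is therefore trivial, and the principal series is irreducible.

It follows that \eqref{eq-std} is a standard module in Langlands position, so it has a unique irreducible quotient. Since $M$ is unitary, and hence semisimple, it is irreducible.

\emph{The multiplicities of $M$ equal two.} The multiplicity of a real orbit in the wave front cycle of $M$ is the number of real points in the fiber of the moment map $T^*(G/P)\to\g$ over a point $x$ of that orbit \cite{Ba}. By \cite{SV}, these are also the multiplicities in the associated cycle.

For $x$ of type $(4,2)$, the fiber consists of the isotropic flags $F_1\subset F_2\subset\C^6$ with
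\[
xF_1=0,\qquad xF_2\subset F_1,\qquad xF_2^\perp\subset F_2.
\]
If $F_1\subset\ker x$ is not the image of $x^3$, then $x$ is regular on $F_1^\perp/F_1$, and no $F_2$ exists. If $F_1$ is the image of $x^3$, then $x$ has type $(2,2)$ on $F_1^\perp/F_1$. The kernel of $x$ there is a plane with a nondegenerate quadratic form, and $F_2/F_1$ is one of its two isotropic lines. So the fiber has two points, and if one is real then so is the other.

Thus $[\gr M]$ has rank two on each open orbit of $\AV(M)$. The reductive centralizer of an element of type $(4,2)$ in the adjoint group is $(O_1\times O_1)/\{\pm1\}$, which has order two. So every irreducible equivariant vector bundle on such an orbit is a line bundle, and $[\gr M]$ is reducible there.
\end{ex}

\end{document}
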